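\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}
\usepackage{enumerate}
\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\first}{first}
\newcommand{\FF}{\mathcal F}
\newcommand{\LL}{\mathcal L}

\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{prp}{Proposition}
\newtheorem{df}{Definition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}

\begin{document}

\title{The free factor graph has finite asymptotic dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the free factor graph of a free group of rank $N\geq 3$ has asymptotic dimension at most $N(2N-1)$, and that it embeds quasi-isometrically in a product of that many trees. The covers are built from the words that can be read in the Stallings graph of a free factor.
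\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a free group of rank $N\geq 3$. The free factor graph $\FF$ has a vertex for each conjugacy class of nontrivial proper free factors of $F$, and two vertices are joined when one has a representative contained in a representative of the other. This graph plays for $\Out(F)$ the role that the curve graph plays for the mapping class group. It is Gromov hyperbolic by a theorem of Bestvina and Feighn \cite{BF}. It is not locally finite, so hyperbolicity gives no bound on its asymptotic dimension. The question we address is whether that dimension is finite.

For the curve graph the answer is known. Bell and Fujiwara \cite{BeFu} proved finiteness using tight geodesics, and this is a main ingredient in the theorem of Bestvina, Bromberg and Fujiwara \cite{BBF} that mapping class groups have finite asymptotic dimension. Bestvina and Bromberg \cite{BB} gave a second proof, with a linear bound, by using train tracks to estimate the capacity dimension of the boundary.

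For $\FF$ the closest result is due to Bestvina, Horbez and Wade \cite{BHW}. Using the description of the Gromov boundary $\partial\FF$ by arational trees (\cite{BR}, \cite{Ham}), they showed that its topological dimension is at most $2N-2$. A bound on topological dimension carries no metric control of the covers, and it leaves the asymptotic dimension open. We know of no earlier finite bound. We prove

\begin{introthm}\label{main}
For every $N\geq 3$ we have $\asdim\FF\leq N(2N-1)$.
\end{introthm}

The same construction gives the metric control at the boundary.

\begin{introthm}\label{trees}
The boundary $\partial \FF$, with a visual metric, has capacity dimension at most $N(2N-1)-1$. The graph $\FF$ embeds quasi-isometrically in a product of $N(2N-1)$ metric trees.
\end{introthm}

We do not claim that these bounds are sharp.

Our construction resembles an idea of Lenzhen and Masur \cite{LM}. To approximate the ergodic measures of a foliation by curves, they take a curve of bounded length far out on a Teichm\"uller ray and replace it by a bounded number of long leaf segments. They then read off, on the base surface, how those segments cross a fixed set of transversals. Here the base surface is a rose, the ray is a sequence of Stallings folds, and the record of crossings is a word. A free factor determines a language, and at each scale all the words of this language are found in a bounded number of long segments. Folding sequences were used by Namazi, Pettet and Reynolds \cite{NPR} to study ergodic decompositions in Outer space. We need no measures, and keep track only of which words occur.

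The proof of Theorem~\ref{main} runs as follows. To a free factor $A$ we associate a language $\LL(A)$ and a quasi-geodesic $p_A$ from a base vertex to $A$, parametrized by a length scale. In Lemma~\ref{locate} we show that one word of length $\ell$ in $\LL(A)$ determines $p_A(\ell)$ up to bounded error. In Lemma~\ref{common} we show that all the factors in a ball have a long word in common. We then order the words, and select from a long word its first subword that reaches a prescribed distance from the base vertex. This selection does not depend on any choice of folds. Proposition~\ref{select} says that it can stabilize at only $N(2N-1)$ values for a given factor, and that it does stabilize at a value shared by the whole ball. The selected words index the required cover.

Several ingredients are variants of known ones. Lemma~\ref{recog} is the usual consequence of bounded cancellation, in the spirit of Moss\'e's recognizability theorem \cite{Mo}. Lemma~\ref{white} is Whitehead's argument with a distance estimate. Lemma~\ref{locate} is related to the projections to folding paths in \cite{BF}, which are also defined by long legal segments. Covering annuli about a base point goes back to Gromov and is used in \cite{BeFu}, and waiting for a quantity with boundedly many values to stabilize is reminiscent of the use of the index in \cite{BB} and \cite{BHW}.

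\section{Background}

Throughout the paper we put $K=N(2N-1)$. Constants depend only on $N$ unless we say otherwise, and the word \emph{bounded} refers to such a constant.

\subsection{Asymptotic dimension and capacity dimension}

The multiplicity of a cover is the largest number of its members that contain a common point.

\begin{df}
A family of metric spaces has $\asdim\leq n$ uniformly if for each $r$ there is $M$ with the following property. Every space in the family has a cover of multiplicity at most $n+1$ by sets of diameter at most $M$, such that each ball of radius $r$ lies in a member of the cover. For a single space $X$ this defines $\asdim X\leq n$.
\end{df}

We will use the Hurewicz theorem of Bell and Dranishnikov.

\begin{thm}[\cite{BD}]\label{hurewicz}
Let $\phi:X\to Y$ be a Lipschitz map from a geodesic metric space to a metric space. Suppose that for each $H$ the preimages of the balls of radius $H$ have $\asdim\leq n$ uniformly. Then $\asdim X\leq \asdim Y+n$.
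\end{thm}

A bounded metric space has \emph{capacity dimension} at most $n$ if there is $\lambda>0$ such that for all small $\tau$ it has an open cover of multiplicity at most $n+1$, mesh at most $\tau$ and Lebesgue number at least $\lambda\tau$. A hyperbolic space is \emph{visual} if all its points are uniformly close to uniform quasi-geodesic rays from a base point.

\begin{thm}[\cite{Bu}]\label{buyalo}
A visual hyperbolic space whose boundary has capacity dimension at most $n$ embeds quasi-isometrically in a product of $n+1$ metric trees.
\end{thm}

\subsection{Marked graphs and the free factor graph}

A \emph{marked graph} is a finite connected graph $G$ without vertices of valence one, together with an identification of $\pi_1(G)$ with $F$ up to conjugacy. Its \emph{natural vertices} are those of valence at least three. They divide $G$ into at most $3N-3$ \emph{natural edges}.

A nontrivial conjugacy class $\gamma$ is \emph{simple} if it lies in a proper free factor. In that case the smallest such factor is a vertex of $\FF$, which we also denote by $\gamma$. We say that $\gamma$ crosses an edge of $G$ a certain number of times if its cyclically reduced representative does. A class that crosses some edge at most once is simple, since it either lies in a proper subgraph or is primitive.

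For each marked graph $G$ choose an embedded circle, and let $\pi(G)\in\FF$ be its class. We write $d$ for the distance in $\FF$. The next theorem collects what we need from \cite[Lemma 3.2 and \S 9]{BF}.

\begin{thm}[Bestvina--Feighn]\label{bf}
\hfill
\begin{enumerate}
\item If a simple class $\gamma$ crosses some edge of $G$ at most $k$ times, then $d(\gamma,\pi(G))$ is at most a constant depending on $k$.
\item The graph $\FF$ is hyperbolic, and fully irreducible automorphisms act loxodromically. The map $\pi$ sends geodesics of the Lipschitz metric on Outer space to reparametrized quasi-geodesics with uniform constants.
\end{enumerate}
\end{thm}

By (1), collapsing a forest in $G$ moves $\pi(G)$ a bounded distance.

\begin{df}
A \emph{natural forest} in $G$ is a subgraph $\Phi$ that contains no circle and consists of all the natural vertices and some of the natural edges. The remaining natural edges are called \emph{long}. A \emph{passage} is a reduced path $e\,x\,e'$, where $e$ and $e'$ are long edges and $x$ is a possibly trivial path in $\Phi$.
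\end{df}

Up to reversal, a passage is the same as a pair of distinct ends of long edges at one component $X$ of $\Phi$. Suppose there are $k_X+2$ ends at $X$. Then $k_X\geq 1$ and $\sum_X k_X=2N-2$, so there are at most $2N$ ends at $X$. Since
$$\binom{k+l+2}{2}-\binom{k+2}{2}-\binom{l+2}{2}=kl-1\geq 0\qquad (k,l\geq 1),$$
the number of passages up to reversal is at most
\begin{equation}\label{count}
\sum_X\binom{k_X+2}{2}\leq\binom{2N}{2}=K.
\end{equation}

\subsection{Languages and fold sequences}

Fix a basis of $F$, let $R$ be the corresponding rose, and let $o=\pi(R)$. A \emph{word} is a reduced word in this basis, and $|w|$ is its length.

A vertex $A$ of $\FF$ is represented by its Stallings graph $\Delta_A$ (\cite{St}). This is a finite connected graph without vertices of valence one, immersed in $R$, so that its oriented edges are labelled by letters.

\begin{df}
The \emph{language} $\LL(A)$ is the set of labels of reduced edge paths in $\Delta_A$.
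\end{df}

The language contains words of every length and is closed under inversion and under taking subwords. If $A<B$ then $\Delta_A$ immerses in $\Delta_B$, so $\LL(A)\subset\LL(B)$.

A \emph{labelled graph} is a marked graph $\Gamma$ with a map $\Gamma\to R$ that induces the marking and sends edges to edges, and such that at least two different labels leave each vertex. Every edge has length one. A \emph{fold} identifies two edges that have the same initial vertex and the same label. The result is a labelled graph with one edge fewer. The only labelled graph that admits no fold is $R$.

For each $A$ we now fix a sequence of folds
$$\cdots\to\Gamma_A(v+1)\to\Gamma_A(v)\to\cdots\to\Gamma_A(N)=R$$
in which $\Gamma_A(v)$ has $v$ edges, and contains $\Delta_A$ as a subgraph when $v$ is large. To construct it, attach loops to a vertex of $\Delta_A$ that spell a basis of a complementary free factor. This gives a labelled graph, and we fold it down to $R$. To continue the sequence in the other direction, take one of the attached arcs, with initial vertex $y\in\Delta_A$ and first letter $b$. Some edge $e$ of $\Delta_A$ ends at $y$ and has a label $a\neq b^{-1}$. Detach the beginning of the arc from $y$, and join it to the initial vertex of $e$ by a new edge labelled $a$. Folding the new edge with $e$ recovers the previous graph, and the step can be repeated indefinitely.

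Put $\Gamma_A(v)=R$ for $1\leq v<N$. There are label preserving maps $\Delta_A\to\Gamma_A(v)$ that commute with the folds. Given $w\in\LL(A)$, we choose a path in $\Delta_A$ with label $w$ and call its image in $\Gamma_A(v)$ the \emph{path of $w$}. It is a reduced path, because its label is reduced. Finally we set
$$p_A(v)=\pi(\Gamma_A(v)),\qquad h_A(v)=d(o,p_A(v)).$$

\begin{lem}\label{path}
There are constants $c$ and $c(k)$, $k\geq 1$, such that the following hold for every $A$.
\begin{enumerate}[(i)]
\item We have $h_A(v)=0$ for $v\leq N$, $|h_A(v+1)-h_A(v)|\leq c$ for all $v$, and $h_A(v)\geq d(o,A)-c$ for all large $v$.
\item If $v\leq v'$ then
$$d(p_A(v),p_A(v'))\leq h_A(v')-h_A(v)+c,\qquad d(p_A(v),A)\leq d(o,A)-h_A(v)+c.$$
\item If $v\leq v'\leq kv$ then $d(p_A(v),p_A(v'))\leq c(k)$.
\item If $h_A(v')>h_A(v)+c+c(k)$ then $v'>kv$.
\end{enumerate}
\end{lem}

\begin{proof}
If $v\leq v'\leq kv$, an embedded circle of $\Gamma_A(v')$ has length at most $kv$ in $\Gamma_A(v)$, so it crosses some edge at most $k$ times. Thus (iii) follows from Theorem~\ref{bf}(1). For large $v$ an embedded circle of $\Delta_A$ is embedded in $\Gamma_A(v)$, so $d(p_A(v),A)$ is bounded. This and (iii) give (i).

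Perform each fold continuously. The resulting maps are $1$-Lipschitz, and they preserve the length of each immersed loop of $\Delta_A$. After the graphs are rescaled to volume one, the Lipschitz distance from a graph to a later one is therefore the logarithm of the ratio of their original volumes. So each finite part of the sequence lies on a geodesic of Outer space. By Theorem~\ref{bf}(2) and the Morse lemma, $p_A(v)$ is a bounded distance from a geodesic joining $o$ to $p_A(v')$ whenever $v\leq v'$. This gives the first inequality in (ii), and letting $v'$ be large gives the second.

For (iv), note that $h_A(v')\leq h_A(v)+c$ if $v'\leq v$, by (ii), and that $h_A(v')\leq h_A(v)+c(k)$ if $v\leq v'\leq kv$, by (iii).
\end{proof}

\section{Lemmas relating words and distance}

The first lemma says that a long word can be read in a labelled graph in only one way, except near its ends.

\begin{lem}\label{recog}
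Let $\Gamma$ be a labelled graph with $v$ edges, let $T$ be its universal cover, and let $f$ be the equivariant map from $T$ to the Cayley tree of $F$. Suppose $\alpha,\beta:[0,\ell]\to T$ are edge paths and $f\alpha=f\beta$ is a geodesic. Then $\alpha(t)=\beta(t)$ for $v<t<\ell-v$.
\end{lem}

\begin{proof}
By bounded cancellation (\cite{Co}, \cite[Lemma 3.1]{BFH}), the image of any segment $[x,y]\subset T$ lies in the $v$-neighborhood of $[f(x),f(y)]$. Hence $[\alpha(0),\beta(0)]$ maps into the ball of radius $v$ about $f\alpha(0)$, and $[\beta(\ell),\alpha(\ell)]$ maps into the ball of radius $v$ about $f\alpha(\ell)$. The geodesic $\alpha$ lies in the union of these two segments and $\beta$. For $v<t<\ell-v$ the point $\alpha(t)$ must then lie on $\beta$. Since $f$ is injective on $\beta$, it equals $\beta(t)$.
\end{proof}

\begin{df}
Let $w\in\LL(A)$, let $\Phi$ be a natural forest in $\Gamma_A(v)$, and let $X$ be a component of $\Phi$. The graph $\Wh(w,X)$ has a vertex for each end of a long edge at $X$. Two ends are joined if the path of $w$ contains the whole of the corresponding passage, in one direction or the other.
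\end{df}

\begin{lem}\label{white}
There is a constant $D>0$ with the following property. Suppose $v\geq N$ and $h_A(\ell)\geq h_A(v)+D$. Then for every $w\in\LL(A)$ of length $\ell$ and every natural forest $\Phi$ in $\Gamma_A(v)$, all the graphs $\Wh(w,X)$ are connected. In particular the path of $w$ contains every long edge.
\end{lem}

\begin{proof}
By Lemma~\ref{path}(iv) we may take $D$ so large that $\ell\geq 20v$. Let $v'=\lfloor\ell/4\rfloor$, so that $v\leq v'\leq\ell\leq 5v'$. Delete $v$ letters from each end of $w$. What remains has more than $2v'$ letters, so its path in $\Gamma_A(v')$ crosses some oriented edge twice. The part between two nearest such crossings is a closed path $\gamma$ of length at most $2v'$ whose label is cyclically reduced. We use the same letter for its image in $\Gamma_A(v)$ and for its conjugacy class.

Suppose some $\Wh(w,X)$ is disconnected. Divide the ends at $X$ into two nonempty sets that are not joined to each other. Collapse $\Phi$, and then split the vertex coming from $X$ into two vertices, one for each set, joined by a new edge $\epsilon$. This gives a marked graph $G$, and $d(\pi(G),p_A(v))$ is bounded.

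The loop $\gamma$ crosses $\epsilon$ once for each visit to $X$ that enters through one of the two sets and leaves through the other. Consider a visit that does not contain the point where $\gamma$ closes up. It is also a visit made by the path of $w$. That path continues for at least $v$ edges beyond each end of $\gamma$, so it contains the whole passage. Such a visit therefore does not cross $\epsilon$. It follows that $\gamma$ crosses $\epsilon$ at most once. So $\gamma$ is simple, and it is a bounded distance from $\pi(G)$.

On the other hand $\gamma$ crosses some edge of $\Gamma_A(v')$ at most twice. So it is a bounded distance from $p_A(v')$, and hence from $p_A(\ell)$ by Lemma~\ref{path}(iii). We have bounded $d(p_A(v),p_A(\ell))$ independently of $D$, which is a contradiction when $D$ is large.
\end{proof}

\begin{lem}\label{mix}
There is a constant $D'>0$ with the following property. If $h_A(\ell)\geq h_A(t)+D'$, then there is a word $u$ of length $t$ such that every word of length $\ell$ in $\LL(A)$ contains $u$ or $u^{-1}$.
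\end{lem}

\begin{proof}
Let $v=3Nt$. Some natural edge of $\Gamma_A(v)$ has length at least $t$, and we let $u$ be a subword of its label of length $t$. Take $D'=D+c(3N)$ and apply Lemma~\ref{white}, with $\Phi$ the set of natural vertices.
\end{proof}

The next lemma shows that a word locates a point of $\FF$, whichever language it was found in.

\begin{lem}\label{locate}
There is a constant $C>0$ such that if $\LL(A)\cap\LL(B)$ contains a word of length $\ell$, then
$$d(p_A(t),p_B(t))\leq C\qquad\text{for all } t\leq\ell.$$
\end{lem}

\begin{proof}
Let $w$ be the common word. By passing to a subword we may assume $t=\ell$, and by symmetry we may assume $h_A(\ell)\geq h_B(\ell)$. If $h_A(\ell)\leq D$, both points are close to $o$. Otherwise, by Lemma~\ref{path}(i), there is $v$ with $N\leq v<\ell$ and
$$h_A(\ell)-D-c\leq h_A(v)\leq h_A(\ell)-D.$$
By Lemma~\ref{path}(ii), $d(p_A(v),p_A(\ell))\leq D+2c$.

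We claim that $d(p_A(v),p_B(v'))$ is bounded for some $v'\leq\ell$. Let $m$ be the least integer such that the natural edges of $\Gamma_A(v)$ of length at most $m$ contain an embedded circle $\zeta$. Then $\zeta$ is simple, it is a bounded distance from $p_A(v)$, and its length is at most $3Nm$. If $m<4N$ then $\zeta$ has bounded length in $R$, and we can take $v'=1$. Assume then that $m\geq 4N$, and put $v'=\lfloor m/4\rfloor$. We have
$$N\leq v'\leq \ell,\qquad 2v'+2\leq m\leq 8v'.$$
Let $\Phi$ be the natural forest formed by the natural vertices and the natural edges of length less than $m$. Lemma~\ref{white} applies to $w$ and $\Phi$.

Let $T$ and $T'$ be the universal covers of $\Gamma_A(v)$ and $\Gamma_B(v')$. Lift the two paths of $w$ to segments $\alpha\subset T$ and $\alpha'\subset T'$ that map to the same parametrized segment of the Cayley tree. Let $Y$ be the set of vertices of $T$ that lie on a lift of a long edge, at distance more than $v'$ from both of its ends.

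We define a map $\theta:Y\to T'$. Let $y\in Y$ lie on the long edge $e$. By Lemma~\ref{white}, $e$ is contained in a translate $g\alpha$ with $g\in F$. The corresponding subsegment of $g\alpha'$ has the same image in the Cayley tree as $e$, and we let $\theta(y)$ be its point corresponding to $y$. By Lemma~\ref{recog} this point does not depend on $g$. Hence $\theta$ is equivariant. Moreover $\theta$ preserves the distance between $y$ and $y'$ whenever their long edges are contained in one translate of $\alpha$.

For each end $\eta$ of a long edge of $T$, let $y_\eta\in Y$ be the point of that edge at distance $v'+1$ from the end. Consider a lift of a component $X$ of $\Phi$. It is a tree of diameter at most $3Nm$, and the ends at it correspond bijectively to the ends at $X$. If two of them, $\eta$ and $\eta'$, are joined in $\Wh(w,X)$, then their edges lie in one translate of $\alpha$. So $\theta(y_\eta)$ and $\theta(y_{\eta'})$ are at distance at most $(3N+2)m$. The graph $\Wh(w,X)$ is connected and has at most $2N$ vertices. Therefore, for any two ends $\eta,\eta'$ at this lift, the distance between $\theta(y_\eta)$ and $\theta(y_{\eta'})$ is at most $2N(3N+2)m$.

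Now follow a lift of $\zeta$ through one period. It runs over at least one and at most $3N-3$ long edges, each of length exactly $m$, and between them it stays in lifts of components of $\Phi$. Adding up the estimates, we see that an element representing $\zeta$ moves a point of $T'$ by at most
$$3N\bigl(1+2N(3N+2)\bigr)m,$$
which is a bounded multiple of $v'$. Thus $\zeta$ crosses some edge of $\Gamma_B(v')$ a bounded number of times. By Theorem~\ref{bf}(1) it is a bounded distance from $p_B(v')$, and the claim is proved.

We now have $d(p_A(\ell),p_B(v'))\leq C'$ for a constant $C'$. Hence
$$h_B(v')\geq h_A(\ell)-C'\geq h_B(\ell)-C',$$
and Lemma~\ref{path}(ii) gives $d(p_B(v'),p_B(\ell))\leq C'+c$. The lemma follows with any $C\geq\max(2D,\,2C'+c)$.
\end{proof}

Conversely, nearby factors share long words. We will need one word that serves for an entire ball.

\begin{lem}\label{common}
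For each integer $r\geq 0$ there is $E(r)\geq 0$ with the following property. If $h_A(\ell)\leq d(o,A)-E(r)$, then there is a word of length $\ell$ that lies in $\LL(B)$ for every $B$ with $d(A,B)\leq r$.
\end{lem}

\begin{proof}
We use induction on $r$, with $E(0)=0$. Put $D''=D'+2C$ and $E(r+1)=E(r)+2D''+2c$. Suppose $h_A(\ell)\leq d(o,A)-E(r+1)$. By Lemma~\ref{path}(i) there are $\ell<\ell_1<\ell_2$ with
$$D''\leq h_A(\ell_1)-h_A(\ell)\leq D''+c,\qquad D''\leq h_A(\ell_2)-h_A(\ell_1)\leq D''+c.$$
Then $h_A(\ell_2)\leq d(o,A)-E(r)$. So there is a word $W$ of length $\ell_2$ that lies in the language of every vertex within distance $r$ of $A$. By Lemma~\ref{mix} there is a word $u_0$ of length $\ell$ such that every word of length $\ell_1$ in $\LL(A)$ contains $u_0$ or $u_0^{-1}$. We show that $u_0$ has the required property.

Let $d(A,B')\leq r+1$, and choose $B$ equal or adjacent to $B'$ with $d(A,B)\leq r$. Since $W\in\LL(A)\cap\LL(B)$, Lemma~\ref{locate} gives $h_B(\ell_2)\geq h_B(\ell_1)+D'$. By Lemma~\ref{mix} there is a word $u$ of length $\ell_1$ that is contained, up to inversion, in every word of length $\ell_2$ in $\LL(B)$. One such word is $W$, so $u\in\LL(A)$. One of the languages $\LL(B)$, $\LL(B')$ contains the other, so they have a word of length $\ell_2$ in common, and thus $u\in\LL(B')$. Since $u$ contains $u_0$ or $u_0^{-1}$, we conclude that $u_0\in\LL(B')$.
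\end{proof}

\section{Selecting words along fold sequences}

Both theorems will follow from the next proposition.

\begin{prp}\label{select}
For each integer $r\geq 0$ there is $E'(r)$ such that the following holds for every $s\geq 0$. One can assign to each vertex $A$ of $\FF$ a set $S(A)$ of at most $K$ words so that
\begin{enumerate}[(i)]
\item if $S(A)\cap S(B)\neq\emptyset$, then $d(A,B)\leq d(o,A)+d(o,B)-2s+C+2c$;
\item if $d(o,A)\geq s+E'(r)$, then some word lies in $S(B)$ for every $B$ with $d(A,B)\leq r$.
\end{enumerate}
\end{prp}

\begin{proof}
Call a word $u$ \emph{deep} if it lies in some language, and $h_A(|u|)\geq s$ for every $A$ with $u\in\LL(A)$. By Lemma~\ref{locate},
\begin{equation}\label{deep}
\text{if } h_A(L)\geq s+C, \text{ then every word of length } L \text{ in } \LL(A) \text{ is deep.}
\end{equation}
Order all words, first by length and then lexicographically. For a word $w$ let $\first(w)$ be the least deep word that is a subword of $w$ or of $w^{-1}$, when there is one. This definition does not refer to any particular free factor. If $w$ is a subword of $w'$, then $\first(w')\leq\first(w)$.

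We now define $S(A)$. If $L\leq v$ and $\Gamma_A(v)$ has an embedded circle of length at most $3NL$, then that circle crosses some edge of $\Gamma_A(L)$ at most $3N$ times. By Theorem~\ref{bf}(1) there is a constant $D_1>0$ such that in this situation $h_A(v)<h_A(L)+D_1$. Put $C_1=C+D_1+2c$.

If $d(o,A)<s+C_1$ we let $S(A)$ be empty. Otherwise let $L_A$ be the least integer with $h_A(L_A)\geq s+C$, and let $v_A$ be the least integer greater than $L_A$ with $h_A(v_A)\geq h_A(L_A)+D_1$. By Lemma~\ref{path}(i) these integers exist, and
\begin{equation}\label{height}
h_A(v_A)\leq s+C_1.
\end{equation}
By the choice of $D_1$, the natural edges of $\Gamma_A(v_A)$ of length at most $L_A$ contain no circle. Together with the natural vertices they form a natural forest $\Phi_A$, whose long edges have length greater than $L_A$. Let
$$S(A)=\{\first(b): b\in\LL(A) \text{ is the label of a passage for } \Phi_A\}.$$
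Each such $b$ is longer than $L_A$, so $\first(b)$ exists by \eqref{deep}. By \eqref{count}, $S(A)$ has at most $K$ elements.

We prove (i). A word $u\in S(A)\cap S(B)$ is deep and lies in $\LL(A)\cap\LL(B)$. By Lemma~\ref{path}(ii),
$$d(p_A(|u|),A)\leq d(o,A)-s+c,$$
and the same holds for $B$. By Lemma~\ref{locate}, $d(p_A(|u|),p_B(|u|))\leq C$. Adding the three inequalities gives (i).

Before proving (ii) we make the following claim. Suppose $d(o,B)\geq s+C_1$. Let $w'\in\LL(B)$, and let $w$ be a subword of length at least $L_B$ that is obtained by deleting at least $2v_B$ letters from each end of $w'$. Then
\begin{equation}\label{between}
\first(w')\leq u\leq\first(w)\qquad\text{for some } u\in S(B).
\end{equation}
Indeed, by \eqref{deep} the word $\first(w)$ exists and has length at most $L_B$. Consider an occurrence of it, or of its inverse, in $w$. The corresponding part of the path of $w'$ in $\Gamma_B(v_B)$ is too short to contain a whole long edge. A reduced path alternates between long edges and paths in $\Phi_B$, and a passage has length at most $2v_B$. So this part lies in a passage that is entirely contained in the path of $w'$. The label $b$ of that passage is a subword of $w'$, and it contains $\first(w)$ or its inverse. Hence $u=\first(b)$ satisfies \eqref{between}.

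We now prove (ii). Let $C_2=c+c(8K+5)+1$, and set
$$E'(r)=C_1+C+C_2+c+E(r)+r.$$
Suppose $d(o,A)\geq s+E'(r)$, and let $\mathcal B$ be the set of vertices within distance $r$ of $A$. Every $B\in\mathcal B$ satisfies $d(o,B)\geq s+C_1$. By Lemma~\ref{path}(i) there is $\ell$ with
$$s+C_1+C+C_2\leq h_A(\ell)\leq s+C_1+C+C_2+c.$$
By Lemma~\ref{common} there is a word $W$ of length $\ell$ that lies in $\LL(B)$ for all $B\in\mathcal B$. For these $B$, Lemma~\ref{locate} and \eqref{height} give
$$h_B(\ell)\geq s+C_1+C_2\geq h_B(v_B)+C_2.$$
So $\ell>(8K+5)v_B$ by Lemma~\ref{path}(iv). Thus the integer $v^*=\lfloor\ell/(8K+5)\rfloor$ satisfies $v^*\geq v_B>L_B$ for every $B\in\mathcal B$.

Define words $w_0,w_1,\ldots,w_{2K+1}$ by letting $w_{2K+1}=W$ and obtaining $w_i$ from $w_{i+1}$ by deleting $2v^*$ letters from each end. Then $|w_0|\geq v^*$. So \eqref{between} applies to each pair $w_i,w_{i+1}$ and to each $B\in\mathcal B$.

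The sequence $\first(w_i)$ is nonincreasing. Suppose it is strictly decreasing. Applying \eqref{between} to $A$, we find $u_i\in S(A)$ with $\first(w_{i+1})\leq u_i\leq\first(w_i)$ for $0\leq i\leq 2K$. Then
$$u_0>u_2>\cdots>u_{2K}$$
are $K+1$ different elements of $S(A)$, which is impossible. Hence $\first(w_i)=\first(w_{i+1})$ for some $i$. Applying \eqref{between} to this pair and to an arbitrary $B\in\mathcal B$, we see that $\first(w_i)\in S(B)$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The function $d(o,\cdot)$ is a Lipschitz map from $\FF$ to the real line, which has asymptotic dimension one. By Theorem~\ref{hurewicz} it is enough to show that, for each $H$, the sets of vertices
$$X_a=\{A: a\leq d(o,A)\leq a+H\},\qquad a\geq 0,$$
have $\asdim\leq K-1$ uniformly.

Fix $r$. If $a\leq E'(r)$, then $X_a$ has diameter at most $2(E'(r)+H)$, and we cover it by one set. Otherwise apply Proposition~\ref{select} with $s=a-E'(r)$, and for each word $u$ put
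$$U_u=\{A\in X_a: u\in S(A)\}.$$
No vertex lies in more than $K$ of these sets. By (ii) each ball of radius $r$ in $X_a$ lies in one of them. By (i) their diameters are at most $2(E'(r)+H)+C+2c$, and this number does not depend on $a$. Therefore $\asdim\FF\leq (K-1)+1=K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{trees}]
Write $(\xi|\xi')$ for the Gromov product at $o$. A visual metric on $\partial\FF$ is comparable to $e^{-\kappa(\xi|\xi')}$ for some $\kappa>0$. For each $\xi\in\partial\FF$ choose an edge path from $o$ to $\xi$ that is a quasi-geodesic with uniform constants, and on it a vertex $A_n(\xi)$ at distance $n$ from $o$. By hyperbolicity there is an integer $r$, independent of $n$, such that
$$d(A_n(\xi),A_n(\xi'))\leq r\qquad\text{whenever } (\xi|\xi')\geq n,$$
and such that for all $\xi,\xi'$
$$(\xi|\xi')\geq n-d(A_n(\xi),A_n(\xi'))-r.$$

For $n\geq E'(r)$ apply Proposition~\ref{select} with $s=n-E'(r)$, and put
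$$V_u=\{\xi\in\partial\FF: u\in S(A_n(\xi))\}.$$
This family has multiplicity at most $K$. By (ii) and the first inequality, for each $\xi$ the set $\{\xi':(\xi|\xi')\geq n\}$ lies in some $V_u$. By (i) and the second inequality, any two points of $V_u$ have Gromov product at least $n-2E'(r)-C-2c-r$. So the interiors of the sets $V_u$ form an open cover whose mesh is at most a fixed multiple of $e^{-\kappa n}$, and whose Lebesgue number is at least a fixed positive multiple of $e^{-\kappa n}$. Hence $\partial\FF$ has capacity dimension at most $K-1$.

The group $\Out(F)$ acts on $\FF$ with finitely many orbits of vertices, and it contains a loxodromic element. So every vertex is uniformly close to a translate of one bi-infinite quasi-geodesic. Since ideal triangles are thin, the vertex is also uniformly close to a quasi-geodesic ray from $o$ to one of the two ends of that translate. Thus $\FF$ is visual, and Theorem~\ref{buyalo} gives the embedding.
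\end{proof}

\end{document}
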